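\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\renewcommand{\S}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title{Periodic diffeomorphisms of $\R^5$ without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a periodic diffeomorphism of $\R^5$ without fixed points. Five is
the least possible dimension, even for homeomorphisms. More precisely, we
determine all pairs $(n,m)$ for which $\R^n$ has a fixed-point-free
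diffeomorphism of order $m$, completing the solution of P\,A~Smith's
fixed-point problem in the smooth category. We also prove that every finite
group acting smoothly on an acyclic $5$--manifold is nevertheless isomorphic to
a subgroup of $\OO(5)$, which answers a question of Guazzi, Mecchia and
Zimmermann.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Smith \cite{Sm1}, a homeomorphism of $\R^n$ of prime
power order has a fixed point. Smith asked what happens for other orders. A
fixed point always exists when $n\le4$, and he showed that it still exists for
$n\le6$ if the map is differentiable and its order is a product of two primes
\cite{Sm2}. In high dimensions there are counterexamples, all of which go back
to a construction of Conner and Floyd \cite{CF}. For every order which is not a
prime power, Kister \cite{Ki} obtained a fixed-point-free diffeomorphism of
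$\R^8$, and Haynes, Kwasik, Mast and Schultz \cite{HKMS} obtained one of
$\R^7$. To our knowledge no example was known in dimension $5$ or $6$, either
smooth or topological.

The purpose of this article is to settle these two dimensions. It turns out
that the answer depends on the number of primes dividing the order. Our main
result is:

\begin{Theorem}\label{thm:main}
The space $\R^n$ admits a diffeomorphism of finite order $m$ without fixed
points if and only if either $n\ge5$ and $m$ has at least three distinct prime
divisors, or $n\ge7$ and $m$ has exactly two.
\end{Theorem}

For instance, $\R^5$ has a fixed-point-free diffeomorphism of order $30$, and
none of smaller order. The new part of Theorem~\ref{thm:main} is the existence
statement for $n=5,6$. The nonexistence statement is essentially due to Smith,
and the case $n\ge7$ is the result of \cite{HKMS}; we include proofs of both,
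since they take little additional space.

We call an orientation-preserving periodic diffeomorphism a \emph{rotation} if
its fixed-point set, the \emph{axis}, is nonempty, connected and of codimension
two. Boileau, Paoluzzi and Zimmermann \cite{BPZ} proved that an integral
homology $3$--sphere other than $\S^3$ has rotations with quotient $\S^3$ for
at most three odd prime orders. The bound is attained by the Brieskorn spheres
$\{z_1^{m_1}+z_2^{m_2}+z_3^{m_3}=0\}\subset\S^5$, on which one rotates the
three coordinates. Our key result is that the same three rotations of $\S^5$
also preserve a copy of Euclidean space:

\begin{Theorem}\label{thm:key}
Let $m_1,m_2,m_3\ge2$ be pairwise coprime integers, and put
$\zeta_j=\exp(2\pi\sqrt{-1}/m_j)$. The isometry
\[
(z_1,z_2,z_3)\longmapsto(\zeta_1z_1,\zeta_2z_2,\zeta_3z_3)
\]
of $\S^5\subset\C^3$ leaves invariant an open set diffeomorphic to $\R^5$.
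Likewise, the isometry $(z_1,z_2)\mapsto(\zeta_1z_1,\zeta_2z_2)$ of
$\S^7\subset\C^2\oplus\C^2$ leaves invariant an open set diffeomorphic to
$\R^7$.
\end{Theorem}

From Conner and Floyd we borrow the idea of iterating a null-homotopic
equivariant self-map of a complex without fixed points. The earlier actions on
Euclidean spaces thicken the resulting mapping telescope. In them the elements
of different prime orders have disjoint fixed-point sets, and in dimensions $5$
and $6$ a linking number forbids this (see Lemma~\ref{lem:axis}). We run the
iteration in the opposite direction. This produces a decreasing sequence of
invariant subsets of the sphere, and our Euclidean space is the
\emph{complement} of their intersection.

These results and their proofs yield the following:

\begin{Corollary}\label{cor:main}
Let $n\ge1$.

{\rm (i)} Every periodic homeomorphism of $\R^n$ has a fixed point if and only
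if $n\le4$.

{\rm (ii)} The sphere $\S^n$ admits a periodic homeomorphism with exactly one
fixed point if and only if $n\ge5$.

{\rm (iii)} A finite group of odd order admits a smooth faithful action on
$\R^5$ without a global fixed point if and only if it is cyclic and its order
has at least three distinct prime divisors.
\end{Corollary}

A second theme of \cite{BPZ} is the comparison of finite transformation groups
with linear ones: it is shown there that a group of odd order acting on a
homology $3$--sphere is abelian of rank at most two, and so embeds in $\SO(4)$.
We refer to Zimmermann \cite{Z} for a survey. Guazzi, Mecchia and Zimmermann
\cite{GMZ} proved that a finite group acting smoothly on an acyclic manifold of
dimension $n=3$ or $4$ embeds in $\OO(n)$, and left the case $n=5$ open. By
Theorem~\ref{thm:main}, even a cyclic group need not have a fixed point at
which to linearise. An analysis of the rotations in the group shows that the
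answer is positive all the same:

\begin{Theorem}\label{thm:linear}
A finite group acting smoothly and faithfully on an acyclic $5$--manifold, in
particular on $\R^5$, is isomorphic to a subgroup of $\OO(5)$.
\end{Theorem}

The action is not required to preserve the orientation. Smoothness cannot be
omitted: Chen, Kwasik and Schultz \cite{CKS} found topological actions on
$\S^4$ of groups which do not embed in $\OO(5)$, and one can take the open cone.

In Section~\ref{s:main} we deduce Theorem~\ref{thm:main} from
Theorem~\ref{thm:key}. The proof of the latter has two steps. In
Section~\ref{s:complex} we build a $2$--complex with a null-homotopic
equivariant self-map, and in Section~\ref{s:spheres} we realise the iterates of
this map by embeddings in the sphere. Section~\ref{s:groups} contains the
proofs of Theorem~\ref{thm:linear} and Corollary~\ref{cor:main}.

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}

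Unless otherwise stated, manifolds and actions are smooth, manifolds have no
boundary (in Theorem~\ref{thm:linear} one may pass to the interior), and
submanifolds are closed subsets. We write $W^Q$ for the fixed-point set of $Q$
in $W$. For a prime $p$, a manifold is called \emph{$p$--acyclic} if it is
orientable and has the mod $p$ homology of a point; orientability is automatic
for $p=2$. An acyclic manifold is $p$--acyclic for every $p$.

Recall that a finite group acting faithfully on a connected manifold acts
faithfully on the tangent space at any fixed point. We shall use three further
standard facts about a $p$--acyclic manifold $W$.

\begin{itemize}
\item[(A)] If a $p$--group $Q$ acts on $W$, then $W^Q$ is $p$--acyclic (Smith
theory; see Bredon \cite[Chapters III and IV]{Br1}). In particular $W^Q$ is
nonempty and connected, and the tangent representations of $Q$ at its points
are all isomorphic.
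\item[(B)] If $\dim W\le2$, then $W$ is a point, a line or a plane, and every
finite group acting on $W$ has a fixed point.
\item[(C)] $\Hom(H_1(W),\Z)=0$, since $H_1(W)$ does not surject onto $\Z/p$.
\end{itemize}

The next lemma, which will be used again in Section~\ref{s:groups}, expresses
the linking number with an axis in equivariant form.

\begin{Lemma}\label{lem:axis}
Let a finite group $G$ act faithfully on an acyclic manifold $M$, leaving
invariant a connected orientable submanifold $F$ of codimension two.

{\rm (i)} There are a representation $\rho\colon G\to\OO(2)$ and a
$\rho$--equivariant map $f\colon M\setminus F\to\S^1$. For each $x\in F$, the
restriction of $\rho$ to the stabiliser $G_x$ is isomorphic to the
representation on the normal plane to $F$ at $x$.

{\rm (ii)} Suppose that $r\in G\setminus\{1\}$ preserves the orientation and
fixes $F$ pointwise. Then, for any prime $p$, every $r$--invariant
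$p$--acyclic submanifold of $M$ meets $F$.
\end{Lemma}

\begin{proof}
The complement of $F$ is connected, and by the Thom isomorphism
$H_1(M\setminus F)$ is infinite cyclic, generated by a meridian. An element
$g\in G$ acts on this group by a sign $\chi(g)$. By averaging we find a closed
$1$--form $\omega$ on $M\setminus F$, with period $1$ on the meridian, such
that $g^*\omega=\chi(g)\omega$ for all $g$. Integrating $\omega$ gives a map
$f\colon M\setminus F\to\R/\Z$ with
\[
f(gy)=\chi(g)f(y)+c(g)
\]
for constants $c(g)$. Define $\rho(g)$ to be the isometry
$\theta\mapsto\chi(g)\theta+c(g)$ of $\R/\Z$.

Consider a small $G_x$--invariant meridian around $x$, parametrised by its
angle in $\R/\Z$. On it $f$ has a lift $\tilde f\colon\R\to\R$ such that
$\tilde f(\theta)-\theta$ has period $1$. If $g\in G_x$ rotates the meridian by
$a$, then $\tilde f(\theta+a)=\tilde f(\theta)+c$ for some lift $c$ of $c(g)$,
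and integrating over $[0,1]$ gives $c=a$. If $g$ reflects the meridian, then
$\chi(g)=-1$ and $\rho(g)$ is a reflection. The two representations of $G_x$
thus have the same character, which proves (i).

Let $W$ be an $r$--invariant $p$--acyclic submanifold disjoint from $F$. By (C),
$f|_W$ lifts to a map $h\colon W\to\R$. Since $W$ is connected, $h(ry)=h(y)+c$
for a constant $c$, and $c\ne0$ because $\rho(r)$ is a nontrivial rotation.
This is incompatible with $r$ having finite order.
\end{proof}

We now prove Theorem~\ref{thm:main}, taking Theorem~\ref{thm:key} for granted.
If $m$ has at least three prime divisors, write it as a product of three
pairwise coprime factors $m_j\ge2$. The isometry of $\S^5$ in
Theorem~\ref{thm:key} has no fixed point, and it has order $m$ on any nonempty
invariant open set. This gives the required diffeomorphism of $\R^5$, and its
product with the identity of $\R^{n-5}$ gives one of $\R^n$. If $m$ has two
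prime divisors and $n\ge7$, we use $\S^7$ in the same way.

Conversely, let a cyclic group $G$ of order $m$ act faithfully on $M=\R^n$
without a fixed point. By (A), $m$ is not a prime power. By (A) and (B), every
subgroup of prime power order has a fixed-point set of dimension at least $3$.
Since $m>2$, some subgroup of prime order preserves the orientation, and its
fixed-point set has codimension at least $2$. Hence $n\ge5$.

It remains to exclude the case where $n\le6$ and $G=P\times Q$, with $P$ a
$p$--group and $Q$ a nontrivial $q$--group, $q$ odd. The codimension of $M^Q$
is even, positive and at most $3$, so it is $2$. The submanifold $M^P$ is
$p$--acyclic and $Q$--invariant. By Lemma~\ref{lem:axis}(ii) it meets $M^Q$, and
so $G$ has a fixed point, a contradiction.\qed

\section{A $2$--complex with a null-homotopic equivariant self-map}
\label{s:complex}

Let $k\ge2$, let $m_1,\dots,m_k\ge2$ be pairwise coprime, and let $m$ be their
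product. In this section and the next,
\[
G=\langle g_1\rangle\times\dots\times\langle g_k\rangle,
\qquad g_i\text{ of order }m_i .
\]
This is a cyclic group of order $m$, generated by $g=g_1\cdots g_k$.

Let $\Gamma$ be the Cayley graph of $G$: its vertex set is $G$, and for each
$h\in G$ and each $i$ there is an edge labelled $x_i$ from $h$ to $hg_i$. The
group $G$ acts freely on $\Gamma$. Let $\Gamma_i$ be the Cayley graph of
$G/\langle g_i\rangle$ with respect to the $g_j$, $j\ne i$. There is a natural
$G$--map $\pi_i\colon\Gamma\to\Gamma_i$, which collapses the edges labelled
$x_i$ and preserves the other labels. It maps the Cayley graph of the subgroup
$\langle g_j: j\ne i\rangle$, a subgraph of $\Gamma$, isomorphically onto
$\Gamma_i$.

Let $Z_i$ be the mapping cylinder of $\pi_i$. We write its points as $[a,s]$,
with $a\in\Gamma$ and $0\le s\le1$, where $[a,0]=\pi_i(a)\in\Gamma_i$ and
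$[a,1]=a$. Let $Z$ be the union of $Z_1,\dots,Z_k$, glued along $\Gamma$. It is
a finite $2$--complex, made of squares and triangles, on which $G$ acts. The
points of $\Gamma_i$ have stabiliser $\langle g_i\rangle$, and all other points
have trivial stabiliser.

\begin{Proposition}\label{prop:selfmap}
There is a $G$--map $\Phi\colon Z\to Z$ which is homotopic, nonequivariantly,
to a constant, and which is given on each $Z_i$ by
\begin{equation}\label{eq:Phi}
\Phi[a,s]=
\begin{cases}
\eta_i(a,2s)\in\Gamma_i, & s\le 1/2,\\
[\varphi(a),2s-1], & s\ge 1/2,
\end{cases}
\end{equation}
for Lipschitz $G$--maps $\varphi\colon\Gamma\to\Gamma$ and
$\eta_i\colon\Gamma\times[0,1]\to\Gamma_i$.
\end{Proposition}

\begin{proof}
We begin with the homotopy type of $Z$.

\begin{Claim}\label{cl:sc}
The complex $Z$ is simply connected.
\end{Claim}

\begin{proof}
Each $\pi_i$ has a section, so it is surjective on fundamental groups. By van
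Kampen's theorem, every loop in $Z$ is homotopic into $\Gamma$. The words
$x_i^{m_i}$ and $[x_i,x_j]$ are defining relators for $G$, so the loops with
these labels, based at all vertices, normally generate the fundamental group of
$\Gamma$. Such a loop is sent by $\pi_i$ to a null-homotopic loop of
$\Gamma_i$, and so it contracts in $Z_i$.
\end{proof}

The map $\varphi$ will replace each letter $x_i$ by a word. For a word $w$ in
the letters $x_j^{\pm1}$, let $\bar w$ be its value in $G$, and let $D(w)$ be
the $1$--chain of the path in $\Gamma$ which starts at $1$ and is labelled $w$.
The $\Z G$--module of $1$--chains is free on the edges $e_j=D(x_j)$, and
$D(uv)=D(u)+\bar uD(v)$. Hence
\begin{equation}\label{eq:fox}
D(uv)-D(vu)=(1-\bar v)D(u)-(1-\bar u)D(v).
\end{equation}
The following claim is where we use that the $m_i$ are coprime.

\begin{Claim}\label{cl:words}
There are words $w_1,\dots,w_k$ such that, for all $i$ and $j$:
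\begin{itemize}
\item[(a)] $\bar w_i=g_i$;
\item[(b)] deleting the letters $x_i^{\pm1}$ from $w_i$ leaves a word which is
trivial in the free group;
\item[(c)] $D(w_iw_j)=D(w_jw_i)$.
\end{itemize}
\end{Claim}

\begin{proof}
Choose positive integers $d_i$ with $d_i\equiv1\pmod{m_i}$ and
$d_i\equiv0\pmod{m/m_i}$. Then $g^{d_i}=g_i$, and $m$ divides $d_id_j$ for
$i\ne j$. The word $\gamma=x_1^{d_1}\cdots x_k^{d_k}$ has value $g$. Let
$N\in\Z G$ be the sum of all elements of $G$, and set
\[
c_i=D(\gamma^{d_i})-\sum_{j\ne i}\frac{d_id_j}{m}\,Ne_j .
\]
Each $Ne_j$ is a $G$--invariant cycle. Thus $\partial c_i=g_i-1$. Applying
\eqref{eq:fox} to the commuting words $\gamma^{d_i}$ and $\gamma^{d_j}$, we
also get
\begin{equation}\label{eq:commute}
(1-g_j)c_i=(1-g_i)c_j .
\end{equation}

Next we check that $\pi_{i*}c_i=0$. Let $N_i$ be the sum of all elements of
$G/\langle g_i\rangle$. This group has order $m/m_i$ and is generated by the
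image of $g$. In its group ring, therefore, $N$ becomes $m_iN_i$ and
$1+g+\dots+g^{d_i-1}$ becomes $(d_im_i/m)N_i$. Now
$D(\gamma^{d_i})=(1+g+\dots+g^{d_i-1})D(\gamma)$, and the coefficient of $e_j$
in $D(\gamma)$ is a sum of $d_j$ group elements. So
\[
\pi_{i*}D(\gamma^{d_i})
=\sum_{j\ne i}\frac{d_im_i}{m}\,d_jN_i\,\pi_{i*}e_j
=\sum_{j\ne i}\frac{d_id_j}{m}\,\pi_{i*}(Ne_j),
\]
as required.

Every cycle of the connected graph $\Gamma$ is carried by a loop at $1$.
Applying this to $c_i-e_i$, we find a word $u_i$ with $\bar u_i=g_i$ and
$D(u_i)=c_i$. Let $v_i$ be obtained from $u_i$ by deleting the letters
$x_i^{\pm1}$. The path from $1$ labelled $v_i$ lies in the copy of $\Gamma_i$
inside $\Gamma$, and its chain corresponds under $\pi_i$ to $\pi_{i*}c_i=0$.
Hence $D(v_i)=0$ and $\bar v_i=1$. The word $w_i=v_i^{-1}u_i$ satisfies (a) and
(b), and $D(w_i)=c_i$. Finally, (c) follows from \eqref{eq:fox} and
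\eqref{eq:commute}.
\end{proof}

Let $\varphi\colon\Gamma\to\Gamma$ be the $G$--map which fixes the vertices and
sends each edge labelled $x_j$, at constant speed, to the path labelled $w_j$
with the same endpoints. Define $\varphi_i\colon\Gamma_i\to\Gamma_i$ in the
same way, using the words $w_j$, $j\ne i$, with the letters $x_i^{\pm1}$
deleted. The maps $\varphi_i\pi_i$ and $\pi_i\varphi$ agree on vertices. On
each edge they are homotopic relative to the endpoints: this holds by
definition for the labels $x_j\ne x_i$, and by (b) for the label $x_i$. Choose
a Lipschitz homotopy on one edge of each label and extend it by the free action
of $G$. This gives a $G$--homotopy $\eta_i$ from $\varphi_i\pi_i$ to
$\pi_i\varphi$, and \eqref{eq:Phi} now defines a $G$--map $\Phi$.

\begin{Claim}\label{cl:H2}
The map $\Phi$ induces zero on $H_2(Z)$.
\end{Claim}

\begin{proof}
Since $\Gamma$ is a graph and $Z_i$ is homotopy equivalent to one, both maps in
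\[
H_2(Z)\longrightarrow H_2(Z,\Gamma)=\bigoplus_iH_2(Z_i,\Gamma)
\stackrel{\partial}{\longrightarrow}\bigoplus_iH_1(\Gamma)
\]
are injective. The image of a class of $H_2(Z)$ is a tuple $(a_1,\dots,a_k)$
with $\pi_{i*}a_i=0$ and $\sum_ia_i=0$. As $\Phi$ preserves every pair
$(Z_i,\Gamma)$, it acts on these tuples by $\varphi_*$ in each entry.

Let $\epsilon_j(a)$ be the sum of the coefficients, in a cycle $a$, of the
edges labelled $x_j$. From $\pi_{i*}a_i=0$ we get $\epsilon_j(a_i)=0$ for
$j\ne i$, and then $\sum_ia_i=0$ gives $\epsilon_i(a_i)=0$ too. So $a_i$ is
carried by a loop whose label lies in the commutator subgroup of the free
group. It follows that $a_i$ is a $\Z G$--linear combination of the squares
$D(x_jx_l)-D(x_lx_j)$. By (c), $\varphi_*$ sends all these squares to zero.
\end{proof}

By Claim~\ref{cl:sc}, $Z$ is homotopy equivalent to a wedge of $2$--spheres.
Claim~\ref{cl:H2} and the Hurewicz theorem then show that $\Phi$ is
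null-homotopic.
\end{proof}

\section{Invariant Euclidean subsets of spheres}\label{s:spheres}

We prove the two statements of Theorem~\ref{thm:key} together. Let $(k,e)$ be
$(3,1)$ or $(2,2)$, and let $\S^n$ be the unit sphere of $(\C^e)^k$, so that
$n=5$ or $7$. The generator $g_i$ of $G$ multiplies the coordinate
$z_i\in\C^e$ by $\zeta_i$ and fixes the others.

Let $\Omega_0\subset\S^n$ be the set where no coordinate vanishes, and for
$i\ge1$ let $\Omega_i$ be the set where $z_i$, and no other coordinate,
vanishes. Correspondingly, put $X_0=Z\setminus\bigcup_i\Gamma_i$ and
$X_i=\Gamma_i$. For each $i\ge0$ the points of $X_i$ and of $\Omega_i$ have the
same stabiliser. Moreover $\dim\Omega_0=n\ge5$ and $\dim\Omega_i=3$ for
$i\ge1$, so that
\begin{equation}\label{eq:dim}
2\dim X_i<\dim\Omega_i\qquad(0\le i\le k).
\end{equation}

A map defined on $Z$ will be called \emph{Lipschitz} if on each cylinder it is
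a Lipschitz function of $(a,s)$. We call a map
$f=(f_1,\dots,f_k)\colon Z\to\S^n$ \emph{admissible} if it is a Lipschitz
$G$--map and $f(X_i)\subset\Omega_i$ for all $i\ge0$. The last condition says
that each coordinate $f_i$ vanishes exactly on $\Gamma_i$.

\begin{Lemma}\label{lem:admissible}
Admissible maps exist. If $f$ is admissible, then $f\circ\Phi$ is a uniform
limit of admissible maps.
\end{Lemma}

\begin{proof}
Let $\lambda_j\colon\Gamma\to\S^1\subset\C\subset\C^e$ send the vertex
$g_1^{a_1}\cdots g_k^{a_k}$ to $\zeta_j^{a_j}$, the edges labelled $x_j$ to
positively oriented arcs of length $2\pi/m_j$, and the other edges to points.
It factors through $\pi_i$ whenever $i\ne j$. Take as $j$th coordinate
$s\lambda_j(a)$ on $Z_j$ and $\lambda_j(a)$ on the other cylinders. Dividing
the resulting vector by its length gives an admissible map.

Now let $f$ be admissible and write $f\circ\Phi=(u_1,\dots,u_k)$. By
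\eqref{eq:Phi} this is a Lipschitz $G$--map, and $u_i$ vanishes exactly on the
part $s\le1/2$ of $Z_i$. Choose $s_0\in(1/2,1)$, and on the part $s\le s_0$ of
$Z_i$ replace $u_i[a,s]$ by
\[
(s/s_0)\,u_i[a,s_0].
\]
The new coordinate is well defined, Lipschitz and equivariant, and it vanishes
exactly on $\Gamma_i$. We do this for each $i$ and normalise. The admissible
maps so obtained converge uniformly to $f\circ\Phi$ as $s_0\to1/2$.
\end{proof}

The next lemma is a general position statement. We prove it by a familiar
measure count (compare Sauer, Yorke and Casdagli \cite{SYC}), using
perturbations which preserve each $\Omega_i$.

\begin{Lemma}\label{lem:position}
Let $\Sigma\subset\S^n$ be a great sphere of dimension at most $2$ which meets
$\Omega_0$. Every admissible map is a uniform limit of injective admissible
maps whose images miss $\Sigma$.
\end{Lemma}

\begin{proof}
The group $H=\mathrm{GL}_e(\C)^k$ acts on $\S^n$ by
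$h\cdot z=hz/\lvert hz\rvert$. This action commutes with $G$, and each
$\Omega_i$ is an orbit. Let $\mathfrak h$ be the Lie algebra of $H$. Embed the
compact polyhedron $Z/G$ piecewise linearly in an affine hyperplane of some
$\R^d$ not containing the origin, and let $b\colon Z\to\R^d$ be the resulting
invariant Lipschitz map. If $y$ and $y'$ lie in different $G$--orbits, then
$b(y)$ and $b(y')$ are linearly independent.

Given an admissible map $f$ and $L\in\Hom_\R(\R^d,\mathfrak h)$, put
\[
f^L(y)=\exp\bigl(Lb(y)\bigr)\cdot f(y).
\]
We restrict $L$ to a closed ball $B$ about $0$, so small that $\exp$ is a local
diffeomorphism at all the points $Lb(y)$. The maps $f^L$ are admissible, have a
common Lipschitz constant, and tend to $f$ as $L\to0$. It suffices to show that
almost every $L\in B$ has the two required properties.

An admissible map is injective on each $G$--orbit, and it separates points of
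different sets $X_i$. So consider a compact set $K$ of pairs
$(y,y')\in X_i\times X_i$ with $y$ and $y'$ in different orbits. For each such
pair the linear map $L\mapsto(Lb(y),Lb(y'))$ is onto
$\mathfrak h\times\mathfrak h$. Hence
\[
L\longmapsto\bigl(f^L(y),f^L(y')\bigr)
\]
is a submersion into $\Omega_i\times\Omega_i$. The set of $L\in B$ for which
these two points are within distance $\delta$ therefore has measure
$O(\delta^{\dim\Omega_i})$, uniformly on $K$ by compactness. On the other hand,
$K$ can be covered by $O(\delta^{-2\dim X_i})$ subsets on each of which every
$f^L\times f^L$ varies by at most $\delta$. Thus the set of $L$ for which $f^L$
identifies some pair in $K$ has measure
$O(\delta^{\dim\Omega_i-2\dim X_i})$ as $\delta\to0$. By \eqref{eq:dim} it is a
null set. Countably many sets $K$ cover all the pairs in question, so $f^L$ is
injective for almost every $L$.

Similarly, for $y\in X_i$ the map $L\mapsto f^L(y)$ is a submersion into
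$\Omega_i$. The sphere $\Sigma$ has codimension at least $3>\dim X_0$ in
$\S^n$. For $i\ge1$ it is not contained in the $3$--sphere $\{z_i=0\}$, so
their intersection is empty or a great sphere of codimension at least
$2>\dim X_i$ in the latter. The same count, applied to compact subsets of each
$X_i$, shows that $f^L(Z)$ misses $\Sigma$ for almost every $L$.
\end{proof}

To recognise Euclidean space we use McMillan's cellularity criterion \cite{Mc},
in its form for cell-like sets (see Daverman \cite[Section 18]{Dv}). Let
$Y\subset\S^n$, $n\ge5$, be a nonempty compact set. Suppose that every
neighbourhood $U$ of $Y$ contains a neighbourhood $U'$ of $Y$ such that
\begin{itemize}
\item[(1)] the inclusion $U'\to U$ is null-homotopic, and
\item[(2)] every loop in $U'\setminus Y$ is null-homotopic in $U\setminus Y$.
\end{itemize}
Then $Y$ is cellular, and so $\S^n\setminus Y$ is homeomorphic to $\R^n$. By
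Stallings \cite{St}, a smooth manifold homeomorphic to $\R^n$, $n\ge5$, is
diffeomorphic to it.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Choose a countable dense subset $\Lambda$ of $\Omega_0$; it is dense in $\S^n$.
Let $\Sigma_1,\Sigma_2,\dots$ be the great spheres spanned by at most three
points of $\Lambda$.

\begin{Claim}\label{cl:nested}
There are $G$--invariant open sets $U_0,U_1,\dots$ in $\S^n$ and admissible
maps $f^{(l)}\colon Z\to U_l$ such that, for $l\ge1$, the closure of $U_l$ lies
in $U_{l-1}\setminus\Sigma_l$ and the inclusion $U_l\to U_{l-1}$ is
null-homotopic.
\end{Claim}

\begin{proof}
Start with $U_0=\S^n$ and any admissible map. Suppose that $U=U_{l-1}$ and
$f^{(l-1)}$ have been constructed. By Lemmas~\ref{lem:admissible} and
\ref{lem:position} there is an injective admissible map
$f^{(l)}\colon Z\to U\setminus\Sigma_l$ which is so close to
$f^{(l-1)}\circ\Phi$ as to be homotopic to it in $U$. By
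Proposition~\ref{prop:selfmap}, $f^{(l)}$ is null-homotopic in $U$. As it is a
homeomorphism onto its image $J$, the inclusion $J\to U$ is null-homotopic.

Extend a null-homotopy from $J\times[0,1]$ to $U\times\{0,1\}$ by the identity
and by a constant. Since $U$ is an absolute neighbourhood retract, the
resulting map extends further to a neighbourhood of its domain in
$U\times[0,1]$. Hence every sufficiently small neighbourhood of $J$ contracts
in $U$. We take for $U_l$ the open $\varepsilon$--neighbourhood of $J$ in the
round metric, with $\varepsilon$ small.
\end{proof}

The set $Y=\bigcap_lU_l=\bigcap_l\overline{U_l}$ is nonempty, compact and
$G$--invariant, and it misses every $\Sigma_l$. Each neighbourhood of $Y$
contains some $U_{l-1}$. So it is enough to check (1) and (2) for $U=U_{l-1}$
and $U'=U_l$, and (1) holds by construction.

A loop in $U_l\setminus Y$ extends to a map of a disc into $U_{l-1}$.
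Triangulate the disc finely and move the images of the vertices to nearby
points of $\Lambda$. Extend linearly over each triangle and project radially to
$\S^n$. This gives an arbitrarily close map whose image lies in the union of
the spheres $\Sigma_j$, and hence in $U_{l-1}\setminus Y$. If the approximation
is close enough, the new boundary loop is homotopic to the original one in
$U_{l-1}\setminus Y$. This proves (2), and so the invariant open set
$\S^n\setminus Y$ is diffeomorphic to $\R^n$.
\end{proof}

\begin{Remark}
For $n=5$ we may choose $U_1$ disjoint from the three coordinate circles of
$\S^5$. The axes of the rotations $g_1,g_2,g_3$ of $\S^5\setminus Y\cong\R^5$
then meet pairwise in these circles, in accordance with
Lemma~\ref{lem:axis}(ii), although no point lies on all three.
\end{Remark}

\section{Finite groups acting on acyclic $5$--manifolds}\label{s:groups}

The proof of Theorem~\ref{thm:linear} uses two results of Guazzi, Mecchia and
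Zimmermann \cite{GMZ} on smooth faithful actions:
\begin{itemize}
\item[(D)] a finite group acting on an acyclic manifold of dimension $n=3$ or
$4$ is isomorphic to a subgroup of $\OO(n)$;
\item[(E)] a finite nonabelian simple group acting on an acyclic $5$--manifold
is isomorphic to one of the alternating groups $\A_5$ and $\A_6$.
\end{itemize}
We also need a consequence of Davis's theory of reflection groups. By a
\emph{reflection} of a $p$--acyclic manifold we mean an involution whose
fixed-point set has an orientable component of codimension one.

\begin{Lemma}\label{lem:reflections}
Let $W$ be a $p$--acyclic (respectively acyclic) manifold, and let $\Delta$ be
a finite group generated by reflections of $W$. Then $W^\Delta$ has the mod $p$
(respectively integral) homology of a point.
\end{Lemma}

\begin{proof}
A connected orientable hypersurface of $W$ is two-sided, so by (C) it separates
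$W$. A reflection in it exchanges the two sides and has no other fixed points.
Thus $\Delta$ is a reflection group in the sense of Davis
\cite[Chapter 10]{Da}. In particular, the reflections in the walls of a chamber
$X$ form a set $I$ of Coxeter generators, and $W^\Delta$ is the intersection of
the mirrors $X_s=X\cap W^s$, $s\in I$. By \cite[Chapter 8]{Da},
\[
H_*(W)\cong\bigoplus_{w\in\Delta}H_*\Bigl(X,\bigcup_{s\in I(w)}X_s\Bigr),
\]
where $I(w)$ is the set of generators with which a reduced word for $w$ can
end. Every subset of $I$ occurs as $I(w)$, with $w$ the longest element of the
subgroup it generates. Hence $X$, and all unions of one or more mirrors, have
the homology of a point with the given coefficients. By induction and the
Mayer--Vietoris sequence, so do all intersections of mirrors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $G$ act on the acyclic $5$--manifold $M$. If there is a fixed point, the
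tangent representation embeds $G$ in $\OO(5)$. We assume that there is none, so
that by (B)
\begin{equation}\tag{$*$}
\text{no $G$--invariant submanifold of $M$ is a point, a line or a plane.}
\end{equation}

\begin{Claim}\label{cl:noreflection}
We may assume that $G$ contains no reflection of $M$.
\end{Claim}

\begin{proof}
Suppose that the subgroup $\Delta$ generated by the reflections is nontrivial.
By Lemma~\ref{lem:reflections} and $(*)$, $W=M^\Delta$ is a $G$--invariant
acyclic manifold of dimension $4$ or $3$. In the first case $G$ embeds in
$\OO(1)\times\Diff(W)$, where the first factor records the action on the two
sides of $W$. In the second case it embeds in $\OO(2)\times\Diff(W)$, by
Lemma~\ref{lem:axis}(i). In both cases (D) shows that $G$ embeds in $\OO(5)$.
\end{proof}

By $(*)$ and Claim~\ref{cl:noreflection}, every nontrivial normal subgroup of
prime power order has a $3$--dimensional fixed-point set. Let $F_1,\dots,F_k$,
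$k\ge0$, be the distinct submanifolds which arise in this way. They are
$G$--invariant, and each is $p$--acyclic for some $p$.

Let $R_i$ be the normal subgroup which fixes $F_i$ pointwise. It acts
faithfully and without reflections on a normal plane, so it is cyclic. Each
nontrivial element of $R_i$ is a rotation with axis $F_i$, since its powers of
prime order have connected fixed-point sets. In particular $R_i\cap R_j=1$ for
$i\ne j$. Let $C$ be the Fitting subgroup of $G$, that is, its largest
nilpotent normal subgroup. It contains every $R_i$, and each of its nontrivial
Sylow subgroups lies in some $R_i$. Hence
\[
C=R_1\times\dots\times R_k
\]
is cyclic, and the orders of the $R_i$ are pairwise coprime.

Let $\rho_i\colon G\to\OO(2)$ be the representation attached to $F_i$ by
Lemma~\ref{lem:axis}, and put $\chi_i=\det\rho_i$. Since $\rho_i$ embeds $R_i$
in $\SO(2)$, we have $hrh^{-1}=r^{\chi_i(h)}$ for $h\in G$ and $r\in R_i$.

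\begin{Claim}\label{cl:axes}
{\rm (i)} The representation $\rho_i$ is trivial on $R_j$ for $j\ne i$.

{\rm (ii)} No point lies on three of the axes $F_i$.

{\rm (iii)} If a subgroup $\Z/2\times\Z/2$ of $G/R_i$ fixes a point $x\in F_i$,
then it acts on $T_xF_i$ as the sum of its three nontrivial characters.
\end{Claim}

\begin{proof}
(i) The group $R_j$ fixes a point of $M\setminus F_i$, so $\rho_i(R_j)$ fixes a
point of the circle. If it were nontrivial, it would be generated by a
reflection. Then $R_j$ would have even order and $R_i$ odd order, and the
reflection would not commute with $\rho_i(R_i)$. But $C$ is abelian.

(ii) At a point on three axes, the tangent representation of the product of the
three groups $R_i$ would contain the three planes $\rho_i$. By (i) these have
no irreducible constituent in common, which is impossible in dimension $5$.

(iii) Every other faithful $3$--dimensional representation of $\Z/2\times\Z/2$
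contains a reflection in a plane. So it suffices to show that no $h\in G$ acts
on $F_i$ as an involution with a $2$--dimensional fixed component $\Sigma$.
Passing to an odd power, we may suppose that the order of $h$ is a power of
$2$, so that $M^h$ is $2$--acyclic. The normal bundle of $\Sigma$ in $M^h$ is
the $h$--fixed part of the normal bundle of $F_i$. It is orientable: this is
clear if its rank is $0$ or $2$, and in rank $1$ it holds because a
hypersurface of a $2$--acyclic manifold is two-sided. Thus $\Sigma$ is
orientable, and $h$ acts on $F_i$ as a reflection. By
Lemma~\ref{lem:reflections}, the common fixed-point set in $F_i$ of the
conjugates of $h$ is a point, a line, or the surface $\Sigma$, which is then a
plane. This contradicts $(*)$.
\end{proof}

Let $E$ be the layer of $G$, the product of its quasisimple subnormal
subgroups. Recall that $E$ is a perfect normal subgroup which commutes with
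$C$, that $E$ modulo its centre is a direct product of nonabelian simple
groups, and that $EC$ contains its own centraliser in $G$ (see Suzuki
\cite[Chapter 6, Section 6]{Su}).

\begin{Claim}\label{cl:layer}
If $E\ne1$, then $E$ is isomorphic to $\A_5$ or $\A_6$, and $G$ embeds in
$\OO(5)$.
\end{Claim}

\begin{proof}
The sum of the $\rho_i$ is faithful on $C$ and trivial on the perfect group
$E$. The centre of $E$ lies in $C$, so it is trivial. By (E), $E$ is a direct
product of copies of $\A_5$ and $\A_6$. Let $L$ be one factor and $K$ its
centraliser in $G$.

Take a subgroup $\A_4$ of $L$, with normal four-group $V$. The involutions of
$V$ are conjugate, so by (A) the three nontrivial characters of $V$ have equal
multiplicity in its tangent representation. This multiplicity must be $1$, and
so $M^V$ is a plane. By (B), $\A_4\times K$ fixes a point of it. The normal
$3$--space at that point is an absolutely irreducible representation of $\A_4$,
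on which $K$ acts by scalars. Hence $K$ embeds in $\OO(1)\times\OO(2)$. In
particular $K$ is solvable, so $E=L$, and $K$ is normal in $G$.

Suppose that $K=1$, so that $G$ is a group of automorphisms of $L$. If
$L=\A_5$, then $G\subset\Sym(5)\subset\OO(5)$. If $L=\A_6$, the tangent
representation of a Sylow subgroup $\Z/3\times\Z/3$ is the sum of a trivial
line and two planes with different kernels. So $L$ has elements of order $3$
with fixed-point sets of dimensions $1$ and $3$. The two classes of elements of
order $3$ in $\A_6$ are therefore not exchanged by $G$, and
$G\subset\Sym(6)\subset\OO(5)$.

Suppose that $K\ne1$. Then $C\ne1$, so $k\ge1$. For a Sylow subgroup $Q$ of
$L$, the submanifold $M^Q$ is $R_1$--invariant, and by
Lemma~\ref{lem:axis}(ii) it meets $F_1$ in some point $x$. Since
$\rho_1(L)=1$, the group $Q$ acts trivially on the normal plane at $x$ and
faithfully on $T_xF_1$. As $\Z/3\times\Z/3$ does not embed in $\OO(3)$, we have
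$L=\A_5$. Moreover, an element $h\in L$ of order $5$ acts on the tangent space
at its fixed points by rotating a single plane. Its trace there differs from
that of $h^2$, so $h$ and $h^2$ are not conjugate in $G$. Hence $G$ induces
only inner automorphisms of $L$, and
\[
G=L\times K\subset\SO(3)\times\OO(1)\times\OO(2)\cong\OO(3)\times\OO(2)
\subset\OO(5).\qedhere
\]
\end{proof}

From now on $E=1$, so $C$ is its own centraliser. By Claim~\ref{cl:axes}(i)
each $\chi_i$ is trivial on $C$, and thus
\begin{equation}\label{eq:kernel}
C=\bigcap_i\ker\chi_i .
\end{equation}
In particular $G/C$ is an elementary abelian $2$--group.

\begin{Claim}\label{cl:two}
There are at most two distinct characters among $\chi_1,\dots,\chi_k$.
\end{Claim}

\begin{proof}
Suppose that there are three. Then $k\ge3$ and $G/C$ has rank at least two. We
distinguish two cases.

\textbf{$C$ has even order.} Number the axes so that $R_1$ has even order; then
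$F_1$ is $2$--acyclic. A Sylow $2$--subgroup of $G/R_1$ is isomorphic to $G/C$,
so it contains a four-group, which fixes a point $x\in F_1$. By
Claim~\ref{cl:axes}(iii) and (A), the fixed-point set in $F_1$ of each of its
three involutions is a line through $x$. For $j\ne1$ the character $\chi_j$ is
trivial on one of these involutions, so $R_j$ commutes with it and preserves
the corresponding line. Having odd order, $R_j$ fixes this line pointwise.
Thus $x$ lies on all the axes, contrary to Claim~\ref{cl:axes}(ii).

\textbf{$C$ has odd order.} Let $\chi_1,\chi_2,\chi_3$ be distinct. The
characters $\chi_1\chi_2$ and $\chi_1\chi_3$ are independent, and a Sylow
$2$--subgroup of $G$ maps isomorphically onto $G/C$. So there is a four-group
$P\subset G$ on which $\chi_1,\chi_2,\chi_3$ remain distinct. After
renumbering, $\chi_1$ and $\chi_2$ are nontrivial on $P$. We can then write
$P=\{1,s_1,s_2,s_3\}$ with $\chi_i(s_i)=1$ for $i=1,2,3$.

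Let $\alpha_i$ be the character of $P$ with kernel $\langle s_i\rangle$, so
that $\alpha_1=\chi_1|_P$ and $\alpha_2=\chi_2|_P$. Write the tangent
representation of $P$ along $M^P$ as
\[
T=a_0\cdot1+a_1\alpha_1+a_2\alpha_2+a_3\alpha_3 .
\]
Then $\dim M^{s_i}=a_0+a_i$, and this is at most $3$ by
Claim~\ref{cl:noreflection}. For $i=1,2,3$ we make two observations.
\begin{itemize}
\item[(a)] If $a_0+a_i\le2$, then $M^P$ meets $F_i$. Indeed, $R_iP$ centralises
$s_i$, so by (B) it has a fixed point in $M^{s_i}$.
\item[(b)] If $M^P$ meets $F_i$, then
$T=\rho_i|_P+\alpha_1+\alpha_2+\alpha_3$. This follows from
Claim~\ref{cl:axes}(iii), since $P\cap R_i=1$.
\end{itemize}

Suppose that $M^P$ meets $F_1$. Having determinant $\alpha_1$, the
representation $\rho_1|_P$ is $1+\alpha_1$ or $\alpha_2+\alpha_3$. In either
case (b) gives $a_0+a_2=2$. By (a) and (b) we get $\rho_1|_P\cong\rho_2|_P$,
which is absurd because the determinants differ. So $M^P$ misses $F_1$, and by
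symmetry it misses $F_2$.

By (a) we now have $a_0+a_1=a_0+a_2=3$. Since $\dim T=5$, it follows that
$a_0=a_3+1$, and hence $a_3\le1$. If $a_3=0$, then (a) and (b) with $i=3$ give
$a_3\ge1$, a contradiction. So $a_0=2$ and $a_1=a_2=a_3=1$. Thus $s_2$ acts on
the $2$--acyclic $3$--manifold $M^{s_1}$ as a reflection in the plane $M^P$.
The dihedral group $R_1\langle s_2\rangle$ acts on $M^{s_1}$, and it is
generated by conjugates of $s_2$ because $R_1$ has odd order. By
Lemma~\ref{lem:reflections} it has a fixed point in $M^{s_1}$. This point lies
in $M^P\cap F_1$, which we have shown to be empty.
\end{proof}

We can now finish the proof. Write $\rho_i(h)$ as
$\theta\mapsto\chi_i(h)\theta+c_i(h)$. For each character $\chi$ occurring
among the $\chi_i$, the formula
\[
\theta\longmapsto\chi(h)\theta+\sum_{i:\,\chi_i=\chi}c_i(h)
\]
defines a representation of $G$ in $\OO(2)$ with determinant $\chi$. By
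Claim~\ref{cl:axes}(i) and coprimality, it is faithful on the product of the
$R_i$ with $\chi_i=\chi$, and trivial on the other $R_i$. The sum of these
representations is therefore faithful on $C$, and by \eqref{eq:kernel} its
kernel lies in $C$. By Claim~\ref{cl:two} it embeds $G$ in
$\OO(2)\times\OO(2)\subset\OO(5)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
\textbf{Part (i).} For $n\ge5$, Theorem~\ref{thm:main} provides examples
without fixed points. The statement for $n\le4$ is classical, and we recall
the argument. A homeomorphism $\psi$ of order at most $2$ has a fixed point by
\cite{Sm1}. Otherwise some power of $\psi$ has prime order $p$ and preserves
the orientation. By Smith theory \cite{Bo}, its fixed-point set is an
orientable mod $p$ cohomology manifold of dimension at most $n-2\le2$, with the
mod $p$ cohomology of a point. Such a space is a topological manifold
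\cite[Chapter V, Section 16]{Br2}, hence a point, a line or a plane. It is
$\psi$--invariant, and a periodic homeomorphism of any of these spaces has a
fixed point.

\textbf{Part (ii).} This is equivalent to (i), by adding or removing the point
at infinity.

\textbf{Part (iii).} Let $G$ have odd order and act on $\R^5$ without a fixed
point. Then $G$ contains no reflection, so the analysis in the proof of
Theorem~\ref{thm:linear} applies. By Claim~\ref{cl:layer} the layer is trivial.
The characters $\chi_i$ are trivial too, so \eqref{eq:kernel} shows that $G=C$
is cyclic. Both implications now follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{Remark}
For homeomorphisms, the only pairs $(n,m)$ which our results leave undecided
are those where $n$ is $5$ or $6$ and $m$ has exactly two prime divisors. The
proof of Lemma~\ref{lem:axis} needs an integer-valued linking number with the
axis, and for a topological action mod $p$ Smith theory does not provide one.
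\end{Remark}

\begin{thebibliography}{99}

\bibitem{BPZ} M Boileau, L Paoluzzi, B Zimmermann, \emph{A characterisation of
$\S^3$ among homology spheres}, Geom. Topol. Monogr. 14 (2008) 83--103.

\bibitem{Bo} A Borel, \emph{Seminar on transformation groups}, Ann. of Math.
Studies 46, Princeton University Press (1960).

\bibitem{Br1} G\,E Bredon, \emph{Introduction to compact transformation
groups}, Academic Press (1972).

\bibitem{Br2} G\,E Bredon, \emph{Sheaf theory}, second edition, Springer (1997).

\bibitem{CKS} W Chen, S Kwasik, R Schultz, \emph{Finite symmetries of $S^4$},
Forum Math. 28 (2016) 295--310.

\bibitem{CF} P\,E Conner, E\,E Floyd, \emph{On the construction of periodic
maps without fixed points}, Proc. Amer. Math. Soc. 10 (1959) 354--360.

\bibitem{Dv} R\,J Daverman, \emph{Decompositions of manifolds}, Academic Press
(1986).

\bibitem{Da} M\,W Davis, \emph{The geometry and topology of Coxeter groups},
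Princeton University Press (2008).

\bibitem{GMZ} A Guazzi, M Mecchia, B Zimmermann, \emph{On finite groups acting
on acyclic low-dimensional manifolds}, Fund. Math. 215 (2011) 203--217.

\bibitem{HKMS} R Haynes, S Kwasik, J Mast, R Schultz, \emph{Periodic maps of
$\R^7$ without fixed points}, Math. Proc. Cambridge Philos. Soc. 132 (2002)
131--136.

\bibitem{Ki} J\,M Kister, \emph{Differentiable periodic actions on $E^8$
without fixed points}, Amer. J. Math. 85 (1963) 316--319.

\bibitem{Mc} D\,R McMillan, Jr, \emph{A criterion for cellularity in a
manifold}, Ann. of Math. 79 (1964) 327--337.

\bibitem{SYC} T Sauer, J\,A Yorke, M Casdagli, \emph{Embedology}, J. Statist.
Phys. 65 (1991) 579--616.

\bibitem{Sm1} P\,A Smith, \emph{Fixed-point theorems for periodic
transformations}, Amer. J. Math. 63 (1941) 1--8.

\bibitem{Sm2} P\,A Smith, \emph{New results and old problems in finite
transformation groups}, Bull. Amer. Math. Soc. 66 (1960) 401--415.

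\bibitem{St} J Stallings, \emph{The piecewise-linear structure of Euclidean
space}, Proc. Cambridge Philos. Soc. 58 (1962) 481--488.

\bibitem{Su} M Suzuki, \emph{Group theory II}, Springer (1986).

\bibitem{Z} B Zimmermann, \emph{On finite groups acting on spheres and finite
subgroups of orthogonal groups}, arXiv:1108.2602.

\end{thebibliography}

\end{document}
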